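\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand \Z {{\mathbb Z}}
\newcommand \R {{\mathbb R}}
\newcommand \C {{\mathbb C}}
\newcommand \B {{\mathbb B}}
\newcommand \E {{\mathcal E}}
\newcommand \la {\langle}
\newcommand \ra {\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Quasi-isometries and finite quotients of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct one-ended hyperbolic groups $G$ and $H$ with isomorphic
Cayley graphs such that $G$ is linear and $H$ has no nontrivial finite
quotient. It follows that residual finiteness, linearity, virtual
torsion-freeness and largeness are not quasi-isometry invariants of
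hyperbolic groups.
\end{abstract}

\maketitle
\section*{Introduction}

Malcev's theorem is the classical source of finite quotients of infinite
groups: every finitely generated linear group is residually finite. The
large scale geometry of a group need not detect these quotients. Deligne
\cite{De} found finite extensions of arithmetic groups which are not
residually finite. Wise \cite{W} found cocompact lattices in products of
trees which are not residually finite, and Burger and Mozes \cite{BM}
found simple ones, although all such lattices are quasi-isometric to a
product of free groups. These examples contain flats, and one is led to
ask what happens in negative curvature. Is a group quasi-isometric to a
residually finite hyperbolic group residually finite? Is a group
quasi-isometric to a linear hyperbolic group linear?

Until recently it was possible that all hyperbolic groups were residually
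finite. The first counterexample is due to OpenAI \cite{O}, and others
appear in \cite{ST} and \cite{LM}. By \cite{KW} there are then infinite
hyperbolic groups with no nontrivial finite quotient. Nonlinear
hyperbolic groups were found earlier (\cite{Ka}, \cite{TT}). To our
knowledge, none of these constructions supplies a quasi-isometric group
with the opposite behaviour. The closest statement we know is a
conditional one of Stark and Woodhouse \cite{SW}. Assuming that some
finite extension of a cocompact rank one lattice is not residually
finite, they build two hyperbolic groups with a common model geometry,
only one of which is residually finite.

Our main theorem answers both questions in the negative.

\begin{theorem}\label{Main}
There are one-ended hyperbolic groups $G$ and $H$ such that:
\begin{itemize}
\item $G$ and $H$ have isomorphic Cayley graphs with respect to suitable
finite generating sets.
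\item $G$ embeds in $\GL_d(\R)$ for some $d$, and maps onto a
non-elementary virtually free group.
\item $H$ has no nontrivial finite quotient.
\end{itemize}
\end{theorem}

Here Cayley graphs are unlabelled and undirected. By the theorems of
Malcev and Selberg, $G$ is residually finite and virtually torsion-free,
while every finite dimensional representation of $H$, over any field, is
trivial. The group $H$ that we construct has torsion. Recall that a group
is {\bf large} if a subgroup of finite index maps onto a non-abelian free
group. We obtain:

\begin{theorem}\label{Invariants}
None of the following properties is a quasi-isometry invariant of
one-ended hyperbolic groups: being residually finite, being linear, being
virtually torsion-free, being large, having a proper subgroup of finite
index.
\end{theorem}

Both groups are built from a cocompact lattice acting on the complex
hyperbolic plane. The lattice acts on a graph of complex geodesics which
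has no triangles, although its quotient by every subgroup of finite index
has one. The absence of triangles lets us twist certain amalgams without
changing the Cayley graph. The triangles in the quotients make the
twisted amalgams collapse in every finite group. The proof does not use
\cite{O}, \cite{ST} or \cite{LM}.

We find the triangles by Galois conjugation. That conjugate varieties
have the same finite covers, and may have different fundamental groups,
goes back to Serre \cite{S1}. For locally symmetric varieties see Milne
and Suh \cite{MS} and Stover \cite{Sto}. Exchanging a finite group for
another of the same order, so as to keep the Cayley graph, is the device
of Dyubina \cite{Dy}. We carry it out by matching two trees of spaces
piece by piece, as Papasoglu and Whyte \cite{PW} do for free products.
Linearity comes from the reflection representations of Tits and Vinberg
\cite{V} and from a bending argument in the manner of Shalen \cite{Sh}.
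Related results on linear amalgams are in \cite{TT} and \cite{DT}.

Our method depends on torsion. We do not know whether both groups in
Theorem \ref{Main} can be torsion-free, or whether $G$ can be cubulated.

\section{Twisting Amalgams}

Let $P$ be a group, let $(C_j)$ be a finite family of subgroups, and let
$D_j$ be a group containing $C_j$. We write $P*_{(C_j)}(D_j)$ for the
result of amalgamating every $D_j$ with $P$ along $C_j$. This is the
fundamental group of a graph of groups in the shape of a star, with $P$
at the center. It acts without inversions on its Bass--Serre tree
(\cite{S2}).

Throughout the paper $Y=(\Z/2\Z)^2$, and $Q$ is the quaternion group of
order $8$. We fix involutions $\alpha,\beta$ in $\Aut(Q)\cong S_4$ whose
product has order $3$.

A {\bf twisting datum} in a group $A$ is a triple $(C,z,\varphi)$, where
$C$ is a subgroup of $A$, $z$ is an involution in the center of $C$, and
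$\varphi:C\to\Aut(Q)$ is a homomorphism with $\varphi(z)=1$. The element
$(-1,z)$ is then central in $Q\rtimes_\varphi C$, and we put
\[
\widetilde C=(Q\rtimes_\varphi C)/\la(-1,z)\ra .
\]
Both $Q$ and $C$ embed in $\widetilde C$, and they meet in
$\la z\ra=\{\pm1\}$. Thus $C$ has index $4$ in $\widetilde C$, as it has
in $C\times Y$. The next lemma says that the geometry of an amalgam
cannot tell these two extensions apart.

\begin{lemma}\label{cayley}
Let $(C_j,z_j,\varphi_j)$ be a finite family of twisting data in a
finitely generated group $A$. Then $A*_{(C_j)}(C_j\times Y)$ and
$A*_{(C_j)}(\widetilde C_j)$ have isomorphic Cayley graphs.
\end{lemma}

\begin{proof}
Let $D_j$ stand for $C_j\times Y$ or $\widetilde C_j$, and let $K_j$ be
$\la z_j\ra\times Y$ or $Q$ accordingly. In both cases $K_j$ is a normal
subgroup of $D_j$ of order $8$, with $D_j=K_jC_j$ and
$K_j\cap C_j=\la z_j\ra$. We generate the amalgam by a finite generating
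set $S$ of $A$ together with the sets $K_j\setminus\la z_j\ra$.

Choose representatives $y_{j0}=1,y_{j1},y_{j2},y_{j3}$ for
$K_j/\la z_j\ra$. Every element of $D_j$ is uniquely $y_{ji}c$ with
$c\in C_j$. Since $K_j$ is normal,
\begin{equation}\label{edges}
(y_{ji}c)^{-1}y_{ji'}c'\in K_j\setminus\la z_j\ra
\quad\Longleftrightarrow\quad
i\neq i'\ \text{ and }\ c^{-1}c'\in\la z_j\ra .
\end{equation}

Choose a set $R_j$ of representatives for $A/C_j$ with $1\in R_j$. Every
element of the amalgam has a unique normal form
\[
a_1y_{j_1i_1}\cdots a_ny_{j_ni_n}\,a ,
\]
where $n\geq0$, $a\in A$, $a_k\in R_{j_k}$, $i_k\neq0$, and $a_k\neq1$
whenever $k>1$ and $j_k=j_{k-1}$. The possible normal forms are the same
for the two amalgams, so they define a bijection between them.

An edge labelled by $S$ changes only the last factor $a$, so these edges
correspond. Any other edge lies in a left coset of some $D_j$. This coset
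has a unique representative $g$ whose normal form has $a\in R_j$, with
$a\neq1$ if $n>0$ and $j_n=j$. If $g'$ is the image of $g$, the bijection
takes $gy_{ji}c$ to $g'y_{ji}c$ for all $i$ and $c$. By (\ref{edges}) the
remaining edges correspond as well.
\end{proof}

Algebraically the two extensions are very different.

\begin{lemma}\label{collapse}
Let $(C,z,\varphi)$ be a twisting datum and let $\psi$ be a homomorphism
from $\widetilde C$ to some group. Suppose there are $x,y\in C$ with
$\varphi(x)=\alpha$ and $\varphi(y)=\beta$ such that $\psi(x)$ and
$\psi(y)$ commute. Then $\psi(Q)=1$. In particular $\psi(z)=1$.
\end{lemma}

\begin{proof}
The commutator $[x,y]$ lies in $\ker\psi$ and acts on $Q$ by
$\theta=(\alpha\beta)^2$. So $\ker\psi$ contains $q^{-1}\theta(q)$ for
all $q\in Q$. As $\theta$ has order $3$, it permutes the three nontrivial
elements of $Q/\{\pm1\}$ cyclically. The elements $q^{-1}\theta(q)$
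therefore map onto $Q/\{\pm1\}$, and so they generate $Q$.
\end{proof}

We also need a criterion for hyperbolicity. A family $(C_j)$ of subgroups
of $P$ is {\bf almost malnormal} if $C_i\cap gC_jg^{-1}$ is finite except
when $i=j$ and $g\in C_i$. We call a family of extensions $C_j\leq D_j$
{\bf standard} if one of the following holds:
\begin{itemize}
\item[(a)] Every $D_j$ is the direct product of $C_j$ and a finite group.
\item[(b)] Every $D_j$ is infinite dihedral, and $C_j$ is its cyclic
subgroup of index $2$.
\end{itemize}

\begin{lemma}\label{combine}
Let $(C_j)$ be a finite almost malnormal family of quasiconvex subgroups
of a hyperbolic group $P$. If the extensions $C_j\leq D_j$ are standard,
then $P*_{(C_j)}(D_j)$ is hyperbolic.
\end{lemma}

\begin{proof}
An amalgam of two hyperbolic groups is hyperbolic if the edge group is
quasiconvex in both and almost malnormal in one of them (\cite{BF},
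\cite{KM}). So $P'=P*_{C_1}D_1$ is hyperbolic.

If $g\in P'\setminus P$ then $P\cap gPg^{-1}$ fixes an edge of the
Bass--Serre tree at the vertex $P$, and so lies in a $P$-conjugate of
$C_1$. It follows that $(C_j)_{j\neq1}$ is almost malnormal in $P'$.
These subgroups are quasiconvex in $P'$, in case (a) because $P$ is a
retract of $P'$, and in case (b) because they are cyclic. The lemma
follows by induction.
\end{proof}

\section{Finding Triangles}

Let $\B$ be the complex hyperbolic plane, the space of negative lines for
a Hermitian form of signature $(2,1)$ on $\C^3$. It is biholomorphic to
the unit ball in $\C^2$, and its group of biholomorphisms is $\PU(2,1)$.
We refer to \cite{Go} for the elementary facts which follow.

A vector $e$ with $\la e,e\ra=1$ determines a complex geodesic $u$,
consisting of the negative lines orthogonal to $e$. This is the fixed set
of the reflection $r_u:x\mapsto x-2\la x,e\ra e$. If $u$ and $v$ are
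given by $e$ and $e'$, put
\[
\kappa(u,v)=|\la e,e'\ra|^2 .
\]
For $u\neq v$ there are three cases. We describe them in the ball, with
$u=\{z_2=0\}$, so that the nearest point projection to $u$ is
$(z_1,z_2)\mapsto(z_1,0)$.
\begin{itemize}
\item If $\kappa<1$ then $u$ and $v$ meet in one point, and the
differential of $r_ur_v$ there has complex trace $4\kappa-2$. If this
point is the origin, $v$ projects onto the disc of Euclidean radius
$\kappa^{1/2}$.
\item If $\kappa=1$ then $r_ur_v$ is parabolic.
\item If $\kappa>1$ we may take $v=\{z_2=(1-\kappa^{-1})^{1/2}\}$. It is
disjoint from $u$ and projects onto the disc of Euclidean radius
$\kappa^{-1/2}$.
\end{itemize}

Let $\Gamma$ be a cocompact lattice in $\PU(2,1)$. A {\bf mirror} of
$\Gamma$ is a complex geodesic $u$ with $r_u\in\Gamma$. The mirrors form
a locally finite family. Hence the stabilizer $\Gamma_u$ acts cocompactly
on $u$, there are finitely many orbits of mirrors, and for each $R$ there
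are finitely many orbits of pairs of mirrors at distance at most $R$.
Since $\Gamma$ has no parabolic elements, we conclude:
\begin{itemize}
\item[(M1)] The values of $\kappa$ on pairs of mirrors form a closed
discrete subset of $[0,\infty)$, and $\kappa(u,v)=1$ only if $u=v$.
\item[(M2)] There is a $b>0$ such that the projection of any mirror to
any other mirror has diameter at most $b$.
\item[(M3)] If $u\neq v$ then $\Gamma_u\cap\Gamma_v$ is finite.
\end{itemize}
Here (M2) follows from (M1) and the radii above, and (M3) holds because
$\Gamma_u\cap\Gamma_v$ preserves the projection of $v$ to $u$.

Put $\kappa_\pm=(3\pm\sqrt5)/8$, and call two mirrors {\bf adjacent} if
$\kappa(u,v)=\kappa_-$. No three mirrors are pairwise adjacent. Indeed
$\kappa_-<1/4$, so the Gram matrix of the three unit vectors would be
strictly diagonally dominant, hence positive definite. This is impossible
in signature $(2,1)$.

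If $M$ is a subgroup of $\Gamma$, an {\bf $M$-triangle} is a triple
$(O_1,O_2,O_3)$ of $M$-orbits of mirrors such that, for all $i\neq j$,
some mirror in $O_i$ is adjacent to some mirror in $O_j$. An $M$-triangle
determines an $M'$-triangle whenever $M\leq M'\leq\Gamma$.

\begin{lemma}\label{galois}
There is a cocompact lattice $\Gamma$ in $\PU(2,1)$ which has an
$M$-triangle for every subgroup $M$ of finite index.
\end{lemma}

\begin{proof}
We start with a lattice which has an honest triangle of mirrors, with
$\kappa_+$ in place of $\kappa_-$. Let $\tau=(1+\sqrt5)/2$, and let $h$
be the Hermitian form with $h(e_i,e_i)=2$ and $h(e_i,e_j)=-\tau$ for
$i\neq j$ on the standard basis of $\C^3$. Its eigenvalues are $2-2\tau$,
$2+\tau$, $2+\tau$. So $h$ has signature $(2,1)$, and it becomes positive
definite when $\sqrt5$ is replaced by $-\sqrt5$. By \cite{BHC}, the
unitary group of $h$ over $\Z[e^{2\pi i/5}]$ projects to a cocompact
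lattice $\Delta$ in $\PU(2,1)$. It contains the three reflections
$r_i:x\mapsto x-h(x,e_i)e_i$. Any two of their mirrors have
$\kappa=\tau^2/4=\kappa_+<1$, and so they meet.

Next we recall two facts from algebraic geometry. A quotient of $\B$ by a
torsion-free cocompact lattice is a smooth projective surface with ample
canonical bundle and $c_1^2=3c_2$. Conversely, by Yau's theorem \cite{Y},
every connected smooth projective surface with these properties is such a
quotient. Holomorphic maps between these surfaces are algebraic.

Secondly, an automorphism $\sigma$ of the field $\C$, applied to the
coefficients of equations, takes a projective variety $X$ to a projective
variety $X^\sigma$. This operation is functorial and gives a bijection on
points. It preserves smoothness, dimension, connected components,
unramified covers and their degrees, ampleness of the canonical bundle,
and Chern numbers. If an automorphism of $X$ fixes a point, the trace of
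its differential there is changed by $\sigma$. We fix $\sigma$ with
$\sigma(\sqrt5)=-\sqrt5$.

Let $\Delta_0$ be a torsion-free normal subgroup of finite index in
$\Delta$, and let $X_0=\Delta_0\backslash\B$. The group
$\Phi_0=\Delta/\Delta_0$ acts faithfully on $X_0$, hence on $X_0^\sigma$.
By Yau's theorem $X_0^\sigma=\Gamma_0\backslash\B$ for a torsion-free
cocompact lattice $\Gamma_0$. We define $\Gamma$ to be the group of all
lifts to $\B$ of the elements of $\Phi_0$ acting on $X_0^\sigma$. This is
a cocompact lattice, with $\Gamma/\Gamma_0=\Phi_0$.

It suffices to find an $M$-triangle when $M$ is normal in $\Gamma$ and
contained in $\Gamma_0$. The group $\Phi=\Gamma/M$ acts faithfully on
$M\backslash\B$, and so on $X=(M\backslash\B)^{\sigma^{-1}}$. The surface
$X$ is a connected unramified cover of $X_0$. Thus $X=M'\backslash\B$,
where $M'\leq\Delta_0$ and $[\Delta_0:M']=[\Gamma_0:M]$. The action of
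$\Phi$ on $X$ covers that of $\Phi_0$ on $X_0$, so its lifts to $\B$ form
a subgroup of $\Delta$. This subgroup contains $M'$ with index
$|\Phi|=[\Delta:M']$, so it is all of $\Delta$. In particular each $r_i$
descends to an involution $f_i\in\Phi$ of $X$.

Consider any holomorphic involution $f$ of one of our quotients of $\B$.
The preimage of its fixed set is the union of the fixed sets of the lifts
of $f$. These form a locally finite family, and they are pairwise
disjoint because the deck group acts freely. For the same reason a lift
with a fixed point is an involution. So it either fixes a single point or
is the reflection in a complex geodesic. The one-dimensional components
of the fixed set of $f$ are therefore the images of the complex geodesics
whose reflections lift $f$. The preimage of each such component is one
orbit of the deck group.

Let $L_i\subset X$ be the image of the mirror of $r_i$. It is a
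one-dimensional component of the fixed set of $f_i$. For $i\neq j$, the
curves $L_i$ and $L_j$ share a point at which the differential of
$f_if_j$ has trace $4\kappa_+-2$.

Now apply $\sigma$. The curve $L_i^\sigma$ is a component of the fixed
set of $f_i$ in $M\backslash\B$, so its preimage is an $M$-orbit $O_i$ of
mirrors of $\Gamma$. The curves $L_i^\sigma$ and $L_j^\sigma$ share a
point at which the differential of $f_if_j$ has trace $4\kappa_--2$. A
lift of this point lies on mirrors $u\in O_i$ and $v\in O_j$, and
$r_ur_v$ lifts $f_if_j$. The trace shows that $u\neq v$ and
$\kappa(u,v)=\kappa_-$. So $(O_1,O_2,O_3)$ is an $M$-triangle.
\end{proof}

From now on $\Gamma$ is this lattice. To build hyperbolic groups we must
also avoid squares of mirrors.

\begin{lemma}\label{graph}
There are a torsion-free subgroup $N$ of finite index in $\Gamma$ and
distinct $N$-orbits of mirrors $V_1,V_2,V_3$ such that:
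\begin{itemize}
\item The adjacency graph on $V=V_1\cup V_2\cup V_3$ has no cycles of
length $3$ or $4$, and no edge with both ends in the same $V_i$.
\item For every subgroup $M$ of finite index in $N$ there is an
$M$-triangle $(O_1,O_2,O_3)$ with $O_i\subset V_i$.
\end{itemize}
\end{lemma}

\begin{proof}
The elements $r_ur_v$, for distinct mirrors $u,v$ at distance at most
$3b$, are nontrivial and lie in finitely many conjugacy classes. As
$\Gamma$ is finitely generated and linear, it has a torsion-free normal
subgroup $N$ of finite index containing none of them. If $v=nu$ with
$n\in N$, then $r_ur_v=(r_unr_u)n^{-1}\in N$. So distinct mirrors in one
$N$-orbit are more than $3b$ apart.

Take a descending sequence of finite index subgroups $M_k$ of $N$ such
that every subgroup of finite index contains one of them. Lemma
\ref{galois} gives an $M_k$-triangle for each $k$. There are finitely
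many $N$-orbits of mirrors, so infinitely many of these triangles
determine the same $N$-triangle $(V_1,V_2,V_3)$. This gives the second
assertion. Adjacent mirrors meet, so no edge has both ends in one $V_i$.
In particular the $V_i$ are distinct.

We have seen that there are no cycles of length $3$. In a cycle
$u_1,u_2,u_3,u_4$, two vertices lie in the same $V_i$. They are more than
$3b$ apart, so they are opposite, say $u_1$ and $u_3$. The points
$u_1\cap u_2$ and $u_3\cap u_2$ are joined by a path made of three arcs,
lying in $u_1$, $u_4$ and $u_3$. Projecting this path to $u_2$, we see
from (M2) that the two points are at most $3b$ apart. This is a
contradiction.
\end{proof}

We fix $N$ and $V$ as in Lemma \ref{graph}, and we fix mirrors
$v_i\in V_i$. The set of neighbours of $v\in V$ is written $\lk(v)$, and
$\st(v)=\lk(v)\cup\{v\}$. By the lemma, $\lk(v)$ spans no edges. For
$u\neq v$ the set $\st(u)\cap\st(v)$ is empty, a single vertex, or a pair
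of adjacent vertices. By (M3) we also have $N_u\cap N_v=1$.

\begin{lemma}\label{generators}
The group $N$ is normally generated by nontrivial elements
$\gamma_1,\dots,\gamma_m$ such that the family $(\la\gamma_j\ra)$ is
almost malnormal in $N$ and no nontrivial power of any $\gamma_j$
preserves a mirror.
\end{lemma}

\begin{proof}
Call a pair of distinct points of $\partial\B$ generic if it does not lie
in the boundary of a single mirror. The mirrors are locally finite and
their boundaries are circles in a $3$-sphere, so the generic pairs form
an open dense set. Call a nontrivial $h\in N$ generic if its pair
$(h^+,h^-)$ of attracting and repelling fixed points is. No nontrivial
power of a generic element preserves a mirror.

The pairs $(h^+,h^-)$ are dense. So given $g\in N$, there is a generic
$h$ such that $(gh^+,h^-)$ is also generic. The pair of fixed points of
$gh^k$ tends to $(gh^+,h^-)$ as $k\to\infty$. Thus $g=(gh^k)h^{-k}$ is a
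product of two generic elements, and $N$ has a finite generating set of
generic elements.

Take the maximal cyclic subgroups containing these generators, and keep
one from each conjugacy class. In a torsion-free hyperbolic group,
pairwise non-conjugate maximal cyclic subgroups form an almost malnormal
family.
\end{proof}

\section{Building the Linear Group}

In this section we construct $G$ and prove that it is hyperbolic, linear
and one-ended. Linear will always mean linear over $\R$.

Let $W$ be the right-angled Coxeter group of the graph on $V$. It is
generated by involutions $s_v$, $v\in V$, subject to the relations that
$s_u$ and $s_v$ commute when $u$ and $v$ are adjacent. For $I\subset V$,
let $W_I$ be the subgroup generated by the $s_v$ with $v\in I$. It is a
retract of $W$. We use the following standard facts; see \cite[Section
2.3]{AB} for the first two.
\begin{itemize}
\item Each $w\in W$ has a finite {\bf support}, the smallest $I$ with
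$w\in W_I$.
\item Each double coset $W_IwW_{I'}$ has a unique shortest element. If
$w$ is that element, $W_I\cap wW_{I'}w^{-1}$ is generated by those $s_u$,
$u\in I$, for which $w^{-1}s_uw=s_{u'}$ for some $u'\in I'$.
\item Distinct generators are not conjugate, and the centralizer of $s_u$
in $W$ is $W_{\st(u)}$.
\end{itemize}

The group $N$ acts on $W$ by permuting the generators. We put
\[
A_0=W\rtimes N,\qquad
C_v=W_{\st(v)}\rtimes N_v=\la s_v\ra\times(W_{\lk(v)}\rtimes N_v),
\]
and we abbreviate $s_{v_i}$ and $C_{v_i}$ to $s_i$ and $C_i$.

\begin{lemma}\label{base}
The group $A_0$ is hyperbolic, and $(C_1,C_2,C_3)$ is an almost malnormal
family of quasiconvex subgroups.
\end{lemma}

\begin{proof}
We begin with malnormality. Since $nC_vn^{-1}=C_{nv}$ for $n\in N$, it is
enough to show that $C_v\cap wC_{v'}w^{-1}$ is finite for $w\in W$,
unless $v=v'$ and $w\in W_{\st(v)}$. Put $I=\st(v)$ and $I'=\st(v')$. We
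may assume that $w$ is shortest in $W_IwW_{I'}$. If $v\neq v'$, let
$v''=v'$. If $v=v'$, let $v''$ be a vertex in the support of $w$ which is
not in $I$. In both cases $v''\neq v$.

Let $pn$ lie in the intersection, with $p\in W_I$ and $n\in N_v$. If
$v\neq v'$ then $n$ fixes $v''$. If $v=v'$ then $w^{-1}pnw\in C_v$ gives
$nwn^{-1}\in W_IwW_I$. As $nwn^{-1}$ has the same length as $w$, it
equals $w$. So $n$ permutes the support of $w$, and a positive power of
$n$ fixes $v''$. In both cases $n=1$, because $N$ is torsion-free and
$N_v\cap N_{v''}=1$.

The intersection is therefore $W_I\cap wW_{I'}w^{-1}$, which is generated
by the $s_u$ with $u\in I\cap I'$ that commute with $w$. Every such $u$
lies in $\st(v)\cap\st(v'')$. So the intersection has order at most $4$.

Next let $U$ be a union of some of the $V_j$, and let $A_U=W_U\rtimes N$.
Let $v\in V$ and $I=\st(v)\cap U$. We claim that
$C=C_v\cap A_U=W_I\rtimes N_v$ is undistorted in $A_U$. It is finitely
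generated, since $N_v$ is finitely generated and has finitely many orbits
in $I$.

Fix a point $o$ on the mirror $v$. For each $n\in N$ choose
$p(n)\in N_v$ so that $p(n)o$ is within a uniformly bounded distance of
the projection of $no$ to $v$. We take $p(n)=n$ for $n\in N_v$. Let
$\varrho:W_U\to W_I$ be the retraction which kills the other generators,
and define
\[
\pi:A_U\to C,\qquad \pi(wn)=\varrho(w)p(n).
\]
This map is the identity on $C$, so the claim follows once we know that
it is Lipschitz.

Multiplying $wn$ on the right by a generator of $N$ changes $p(n)$ by a
bounded amount, because projection to $v$ does not increase distances.
Now multiply by $s_j$, where $V_j\subset U$. We have $wns_j=ws_un$ with
$u=nv_j$. If $u\notin I$ the value of $\pi$ does not change. If $u\in I$
it is multiplied on the right by $s_{u'}$, where $u'=p(n)^{-1}u$. When
$u=v$ this is $s_v$. Otherwise $no$ is at distance $d(o,v_j)$ from $u$,
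so by (M2) its projection to $v$ is within $d(o,v_j)+b$ of the point
$u\cap v$. Hence $u'$ passes within a bounded distance of $o$, which
leaves finitely many possibilities for $s_{u'}$. This proves the claim.

Finally, if $V_i$ is not contained in $U$ and $C=C_i\cap A_U$, then
comparing presentations gives
\begin{equation}\label{steps}
A_{U\cup V_i}=A_U*_C(C\times\la s_i\ra).
\end{equation}
The subgroup $C$ is undistorted and almost malnormal in $A_U$. Starting
from the hyperbolic group $N$, three applications of Lemma \ref{combine}
show that $A_0$ is hyperbolic. The claim with $U=V$ shows that the $C_i$
are quasiconvex.
\end{proof}

By Lemmas \ref{base} and \ref{combine}, the group
\[
G_0=A_0*_{(C_i)}(C_i\times Y)
\]
is hyperbolic. Its presentation shows that $G_0=\widehat W\rtimes N$,
where $\widehat W$ is the right-angled Coxeter group of the following
graph on $\widehat V=V\times\{0,1,2\}$. Two distinct vertices $(u,i)$ and
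$(v,j)$ are joined if $u=v$, or if $u$ is adjacent to $v$ and $ij=0$. The
vertex $(v,0)$ corresponds to $s_v$, and $(v,1),(v,2)$ correspond to the
generators of a conjugate of one of the copies of $Y$.

\begin{lemma}\label{reflection}
The group $G_0$ is linear.
\end{lemma}

\begin{proof}
For $i,j\in\{0,1,2\}$ let $\ell_{ij}$ be the affine function on $\R$ with
$\ell_{ij}(1)=\delta_{ij}$, whose value at $\kappa_-$ is $0$ if $ij=0$
and $-1$ otherwise. For a constant $\lambda>0$ put
\[
B\big((u,i),(v,j)\big)=
\ell_{ij}(\kappa)-\lambda(\kappa-1)^2(\kappa-\kappa_-)^2,
\qquad \kappa=\kappa(u,v).
\]
This function on $\widehat V\times\widehat V$ is symmetric and
$N$-invariant. It equals $1$ on the diagonal and $0$ on edges. By (M1) we
can take $\lambda$ so large that $B\leq-1$ on all other pairs.

For any such $B$, the formula
\[
s_xf=f-2f(x)B(x,\cdot)\qquad(x\in\widehat V)
\]
defines an action of $\widehat W$ on the real functions on $\widehat V$.
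Moreover, if $w\neq1$ then $w$ takes the constant function $\mathbf 1$ to
a function with a negative value. This is Tits' theorem on the dual of
the geometric representation, in the form given in \cite{V} and
\cite[Chapter 4]{BB}. It applies in infinite rank because each $w$ has
finite support. Together with the permutation action of $N$, it gives an
action of $G_0$.

Let $\E$ be the span of $\mathbf 1$ and the functions $B(x,\cdot)$. It is
invariant under $G_0$. If $P_v$ is the orthogonal projection of $\C^3$
onto the positive line defining $v$, then $\kappa(u,v)=\tr(P_uP_v)$. So
on each set $V\times\{j\}$, every function in $\E$ is a polynomial of
degree at most $4$ in the real and imaginary parts of the entries of
$P_v$. Hence $\E$ is finite dimensional.

Since $N$ fixes $\mathbf 1$, an element $wn$ acting trivially on $\E$ has
$w=1$. So the sum of $\E$ and a faithful representation of the quotient
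$N$ is a faithful representation of $G_0$.
\end{proof}

The remaining amalgams are over two-ended subgroups, and one lemma
handles them all.

\begin{lemma}\label{bend}
Let $(C_j)$ be a finite almost malnormal family of two-ended subgroups of
a linear hyperbolic group $P$. If the extensions $C_j\leq D_j$ are
standard, then $P*_{(C_j)}(D_j)$ is linear and hyperbolic.
\end{lemma}

\begin{proof}
Two-ended subgroups of hyperbolic groups are quasiconvex. By Lemma
\ref{combine} and the induction in its proof, it suffices to show that a
single amalgam $\Pi=P*_CD$, with $D\neq C$, is linear.

There is a representation $\rho:\Pi\to\GL_d(\R)$ which is faithful on
$P$. In case (a) this holds because $P$ is a retract. In case (b), view
$P$ as a group of real matrices, let $\gamma$ generate $C$, and choose a
real matrix $S$ with $S\gamma S^{-1}=\gamma^{\mathsf T}$. Put
\[
\rho(p)=\begin{pmatrix}p&0\\0&(p^{\mathsf T})^{-1}\end{pmatrix},\qquad
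J=\begin{pmatrix}0&S^{-1}\\S&0\end{pmatrix}.
\]
Then $J^2=1$ and $J\rho(\gamma)J=\rho(\gamma)^{-1}$, so $\rho$ extends to
$\Pi$.

We next find a function $\mu:\Pi\to\R$ such that:
\begin{itemize}
\item $\mu(1)=0$, and $\mu(cgc')=\mu(g)$ for $c,c'\in C$.
\item $\mu$ does not vanish on $(P\cup D)\setminus C$.
\item The right translates of $\mu$ span a finite dimensional space $\E$.
\end{itemize}
Let $\la\gamma\ra$ be an infinite cyclic normal subgroup of $C$. For each
word $\omega$ in the commutator subgroup of the free group on two
letters, put
\[
f_\omega(g)=\tr\rho\big(\omega(\gamma,g\gamma g^{-1})\big)-d .
\]
This is a regular function of $\rho(g)\in\GL_d(\R)$. By Hilbert's basis
theorem there is a finite set $\Omega$ of such words whose functions have
the same common zeros as all the $f_\omega$. Enlarge $\Omega$ so that it
is closed under inverting either letter. Let $\chi$ be $0$ on the kernel
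of the homomorphism $\Pi\to D/C$ which kills $P$, and $1$ elsewhere. We
set
\[
\mu=\chi+\sum_{\omega\in\Omega}f_\omega^2 .
\]

Replacing $g$ by $cgc'$ changes the pair $(\gamma,g\gamma g^{-1})$ only
by a simultaneous conjugation and by inverting entries. This gives the
first property. The third holds because $\mu$ is a sum of products of
matrix coefficients of finite dimensional representations. For the
second, note that $\mu\geq1$ on $D\setminus C$. Suppose that $g\in P$ and
$\mu(g)=0$. Then every element of the commutator subgroup of
$L=\la\gamma,g\gamma g^{-1}\ra$ has trace $d$. Applying this to powers,
we see that every such element is unipotent. By Kolchin's theorem $L$ is
solvable, and as $P$ is hyperbolic, $L$ is virtually cyclic. So
$C\cap gCg^{-1}$ is infinite, and $g\in C$.

Let $\Pi$ act on $\E$ by right translation, and define $T:\E\to\E$ by
$Tf=f(1)\mu$. This operator is nonzero. It commutes with $C$, since $\mu$
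is right $C$-invariant and every $f\in\E$ is left $C$-invariant. It also
satisfies
\[
TgT=\mu(g)T\qquad(g\in\Pi),
\]
and in particular $T^2=0$. For $t\in\R$ we can therefore define a
representation $\rho_t$ of $\Pi$ on $\E$ by
\[
\rho_t(p)=p\quad(p\in P),\qquad \rho_t(x)=(1+tT)\,x\,(1-tT)\quad(x\in D).
\]

An element of $\Pi\setminus P$ can be written
$g=p_0x_1p_1\cdots x_np_n$, with $n\geq1$, $x_i\in D\setminus C$,
$p_i\in P$, and $p_1,\dots,p_{n-1}\notin C$. Then $\rho_t(g)$ is a
polynomial in $t$ in which $t^{2n}$ has coefficient
\[
(-1)^n\mu(x_1)\mu(p_1)\cdots\mu(p_{n-1})\mu(x_n)\;p_0Tp_n\neq0 .
\]
So $\rho_t(g)=1$ for only finitely many $t$. As $\Pi$ is countable, some
$\rho_t$ has its kernel inside $P$, and then $\rho\oplus\rho_t$ is
faithful.
\end{proof}

We now pass from $G_0$ to $G$ in three steps. Their purpose is to provide
enough twisting data to carry a collapse from $W$ to $N$.

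\medskip\noindent{\bf Step 1.}
The family $(\la\gamma_j\ra)$ of Lemma \ref{generators} is almost
malnormal in $G_0$. Indeed, suppose that $wn$ conjugates $\gamma_i^a$
into $\la\gamma_j\ra$, where $a\neq0$, $w\in\widehat W$ and $n\in N$.
Projecting to $N$ gives $i=j$ and $n\in\la\gamma_i\ra$, and it follows
that $w$ commutes with $\gamma_i^a$. So $\gamma_i^a$ permutes the support
of $w$. No nontrivial power of $\gamma_i$ preserves a mirror, so $w=1$.

Let $D_j$ be the infinite dihedral group generated by involutions
$x_{2j-1}$ and $x_{2j}$, with $x_{2j-1}x_{2j}$ identified with
$\gamma_j$. By Lemma \ref{bend}, the group
\[
G_1=G_0*_{(\la\gamma_j\ra)}(D_j)
\]
is linear and hyperbolic.

\medskip\noindent{\bf Step 2.}
For $k=1,2$ and $1\leq l\leq2m$, let $E_{kl}=\la s_k,x_l\ra$. We claim
that these groups are infinite dihedral and form an almost malnormal
family in $G_1$.

In the Bass--Serre tree of Step 1 the edge stabilizers are torsion-free,
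so each involution fixes exactly one vertex. It follows that
$s_1,s_2,x_1,\dots,x_{2m}$ are pairwise non-conjugate in $G_1$. For two
conjugate ones would lie in the same vertex group and be conjugate there,
whereas $s_1,s_2$ have different images in the abelianization of $G_0$,
and $x_{2j-1},x_{2j}$ have different images in that of $D_j$.

The vertices fixed by $s_k$ and $x_l$ are the ends of an edge $e$, with
stabilizer $\la\gamma_j\ra$ for some $j$. So $E_{kl}$ is infinite
dihedral, and the translates of $e$ under it form a line $L_{kl}$. An
element which preserves $L_{kl}$ and fixes $e$ fixes the line pointwise,
so it lies in $\la\gamma_j\ra\cap s_k\la\gamma_j\ra s_k=1$. Thus $E_{kl}$
is the full stabilizer of $L_{kl}$.

If $E_{kl}\cap gE_{k'l'}g^{-1}$ is infinite it contains a translation, so
$gL_{k'l'}=L_{kl}$ and $gE_{k'l'}g^{-1}=E_{kl}$. Every involution in
$E_{kl}$ is conjugate to $s_k$ or $x_l$. Hence $(k',l')=(k,l)$, and then
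$g\in E_{kl}$. This proves the claim.

Take new involutions $t_{kl}$. By Lemma \ref{bend}, the group
\[
G_2=G_1*_{(E_{kl})}(E_{kl}\times\la t_{kl}\ra\times Y)
\]
is linear and hyperbolic.

\medskip\noindent{\bf Step 3.}
Let $F_l=\la t_{1l},t_{2l},x_l\ra$. We claim that
$\la t_{1l},t_{2l}\ra$ is infinite dihedral, that
$F_l=\la t_{1l},t_{2l}\ra\times\la x_l\ra$, and that the family $(F_l)$
is almost malnormal in $G_2$.

In the Bass--Serre tree of Step 2, let $o$ be the vertex $G_1$. For
$k=1,2$ let $e_k$ be the edge from $o$ to the vertex
$o_k=E_{kl}\times\la t_{kl}\ra\times Y$. The involution $t_{kl}$ fixes
$o_k$ and moves $e_k$. So $\la t_{1l},t_{2l}\ra$ is infinite dihedral,
and it acts faithfully on a line $L_l$ with fundamental domain
$e_1\cup e_2$. The element $x_l$ commutes with both involutions and fixes
$e_1$ and $e_2$, so it fixes $L_l$ pointwise.

The vertices $o,o_1,o_2$ lie in different $G_2$-orbits. So any element
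preserving $L_l$, after multiplication by an element of
$\la t_{1l},t_{2l}\ra$, fixes $o$, $e_1$ and $e_2$. It then lies in
$E_{1l}\cap E_{2l}$. By Step 2 this is a finite subgroup of an infinite
dihedral group, so it equals $\la x_l\ra$. Thus $F_l$ is the asserted
product, and it is the full stabilizer of $L_l$. For $l\neq l'$ the edges
of $L_l$ and $L_{l'}$ lie in different orbits. Almost malnormality
follows, as in Step 2, by looking at the axis of a common translation.

\medskip
We define
\[
G=G_2*_{(F_l)}(F_l\times Y).
\]

\begin{lemma}\label{G}
The group $G$ is linear, hyperbolic and one-ended, and it maps onto a
non-elementary virtually free group.
\end{lemma}

\begin{proof}
It is linear and hyperbolic by Step 3 and Lemma \ref{bend}. Killing all
generators except those of two copies of $Y$ gives a map onto $Y*Y$.

Suppose that $G$ acts without inversions on a tree with finite edge
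stabilizers. The one-ended group $N$ fixes a vertex $p$. By (\ref{steps})
and the construction, $G$ is obtained from $N$ by repeatedly adjoining a
group $D$ which has an infinite subgroup $C$ of finite index inside the
group already built. If $C$ fixes $p$ then $D$ has a finite orbit, so it
fixes a vertex. This vertex is $p$, because the infinite group $C$ fixes
only one. By induction $G$ fixes $p$. Stallings' theorem on ends now
shows that $G$ is one-ended.
\end{proof}

\section{Obstructing Finite Quotients}

In this section we twist $G$ and prove Theorem \ref{Main}.

Our construction gives a presentation of $G$ in which each copy of $Y$
occurs only in its own relations and in relations saying that it commutes
with one of the subgroups
\begin{equation}\label{list}
C_i,\qquad E_{kl}\times\la t_{kl}\ra,\qquad F_l .
\end{equation}
Let $A$ be the group presented by omitting all the copies of $Y$ and the
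relations involving them. Killing these copies is a retraction of $G$
onto $A$. So $A$ is the subgroup of $G$ generated by $A_0$, the $x_l$ and
the $t_{kl}$. It is finitely generated, it contains the groups
(\ref{list}), and
\[
G=A*_{(C)}(C\times Y),
\]
where $C$ runs over the list (\ref{list}).

We make each group in this list into a twisting datum.
\begin{itemize}
\item For $C_i=\la s_i\ra\times(W_{\lk(v_i)}\rtimes N_{v_i})$ take
$z=s_i$. Let $j<k$ be the two indices other than $i$. Let $\varphi$ kill
$s_i$ and $N_{v_i}$. For $u\in\lk(v_i)$, put $\varphi(s_u)=\alpha$ if
$u\in V_j$, and $\varphi(s_u)=\beta$ if $u\in V_k$. This defines a
homomorphism, because $\lk(v_i)$ spans no edges and $N_{v_i}$ preserves
$V_j$ and $V_k$.
\item For $E_{kl}\times\la t_{kl}\ra$ take $z=t_{kl}$, with
$\varphi(z)=1$, $\varphi(s_k)=\alpha$ and $\varphi(x_l)=\beta$.
\item For $F_l$ take $z=x_l$, with $\varphi(z)=1$,
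$\varphi(t_{1l})=\alpha$ and $\varphi(t_{2l})=\beta$.
\end{itemize}
In the last two cases $\varphi$ is well defined because the group is the
product of $\la z\ra$ and an infinite dihedral group. We set
\[
H=A*_{(C)}(\widetilde C).
\]

\begin{lemma}\label{H}
Every homomorphism from $H$ to a finite group is trivial.
\end{lemma}

\begin{proof}
Let $\psi$ be such a homomorphism and let $M=N\cap\ker\psi$. This is a
normal subgroup of finite index in $N$. For $u\in V$, the element
$\psi(s_u)$ depends only on the $M$-orbit of $u$.

Fix $i$, and let $j<k$ be the other two indices. Lemma \ref{graph} gives
an $M$-triangle $(O_1,O_2,O_3)$ with its orbits in $V_1,V_2,V_3$
respectively. Since $M$ is normal, we may translate it by an element of
$N$ so that $v_i\in O_i$. As $M$ is transitive on $O_i$, the mirror $v_i$
has neighbours $u\in O_j$ and $u'\in O_k$. Some mirror in $O_j$ is
adjacent to some mirror in $O_k$, and the corresponding generators
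commute. So $\psi(s_u)$ and $\psi(s_{u'})$ commute. By Lemma
\ref{collapse}, $\psi$ kills the copy of $Q$ in $\widetilde C_i$, and
with it $s_i$. This holds for $i=1,2,3$, so $\psi$ kills $W$.

Now $\psi(s_1)$ and $\psi(s_2)$ are trivial, so they commute with every
$\psi(x_l)$. Lemma \ref{collapse}, applied to the data of the second
kind, shows that $\psi$ kills their copies of $Q$ and all the $t_{kl}$.
Applied next to the data of the third kind, it shows that $\psi$ kills
the remaining copies of $Q$ and all the $x_l$.

It follows that $\psi$ kills each $\gamma_j=x_{2j-1}x_{2j}$. These
elements normally generate $N$, so $\psi$ kills $N$. We have now
accounted for a generating set of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Lemma \ref{cayley}, $G$ and $H$ have isomorphic Cayley graphs. Lemma
\ref{G} gives the properties of $G$. Hyperbolicity and the number of ends
depend only on the Cayley graph, so $H$ is also hyperbolic and one-ended.
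By Lemma \ref{H} it has no nontrivial finite quotient.
\end{proof}

The group $H$ contains $Q$ and has no proper subgroup of finite index, so
it has none of the properties listed in Theorem \ref{Invariants}. The
group $G$ has all of them, and this proves that theorem.

\end{document}
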